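# Optimality of the Classical Sobolev Exponent for Quasilinear Wave Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the low-regularity Cauchy problem for symmetric systems of $N$ quasilinear wave equations. This class contains the elastic wave system of every strongly elliptic hyperelastic material. In three dimensions, the energy method gives local well-posedness in $H^s$ for $s>7/2$, and for a single equation Smith and Tataru lowered this to $s>3$. We prove that for systems the classical exponent $7/2$ is optimal. More precisely, if $s_N$ is the optimal exponent for systems of $N$ equations and $4\mid N$, then
$$\frac72-\frac1{2N}\le s_N\le \frac72-\frac1{3N}.$$
The lower bound comes from explicit variational systems whose linear part is the flat wave operator. The upper bound holds for large data, with no decoupling and no restriction on the multiplicities of the characteristics. The classical exponent is likewise optimal in every dimension $d\ge2$. We also characterize the first-order symmetric hyperbolic operators for which Kato's exponent can be lowered regardless of the nonlinearity.

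## 1. Introduction

In this paper, we determine how much of the low-regularity theory of quasilinear wave equations survives for systems. The unknown $u:\mathbb R^{1+d}\to\mathbb R^N$, $d\ge2$, solves
$$G^{\alpha\beta}(\partial u)\,\partial_\alpha\partial_\beta u=0.\tag{1.1}$$
Here, the $G^{\alpha\beta}=G^{\beta\alpha}$ are real symmetric $N\times N$ matrices. They depend smoothly on $U=\partial u=(\partial_tu,\nabla u)$ in an open set $\mathcal O\ni0$, where we assume the hyperbolicity condition
$$G^{00}(U)<0,\qquad A(U,\xi):=G^{jk}(U)\xi_j\xi_k>0\quad(\xi\ne0).\tag{1.2}$$

The main examples are the Euler–Lagrange equations of the action $\iint\{\frac12|\partial_tu|^2-W(\nabla u)\}\,dx\,dt$, namely
$$\partial_t^2u=\operatorname{div}W'(\nabla u).\tag{1.3}$$
For $N=d=3$, this is the elastic wave system with stored energy $W$, and (1.2) is strong ellipticity.

### 1.1. Main Results

**Definition 1.1.** Let $\sigma=s-1$. The system is *locally well-posed* for $u\in H^s$, or for $U\in H^\sigma$, if the following holds. For each compact $K\subset\mathcal O$ and each $D>0$, there is $T_*>0$ such that all data with values in $K$ and $\|U(0)\|_{H^\sigma}\le D$ launch a solution with
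$$U\in C([0,T_*];H^\sigma),\qquad\partial U\in L^2([0,T_*];L^\infty).$$
The solution is unique in this class and depends continuously on the data in $C([0,T_*];H^\sigma)$.

The system is *ill-posed* if both of the following hold.

* *Norm inflation.* For every $\varepsilon>0$, there is a smooth compactly supported solution on some $[0,t_\varepsilon]$, $t_\varepsilon<\varepsilon$, with
$$|U|<\varepsilon,\qquad\|U(0)\|_{H^\sigma}<\varepsilon,\qquad\|U(t_\varepsilon)\|_{H^\sigma}>\varepsilon^{-1}.$$
* *Non-existence.* There are compactly supported data, arbitrarily small in $H^\sigma$, that have no solution in $L^\infty([0,T];H^\sigma)$ for any $T>0$.

Hughes–Kato–Marsden [14] proved local well-posedness for $s>\frac d2+2$. This exponent turns out to be optimal for the class (1.1), although it is optimal for no member of the class.

**Theorem 1.2 (Main theorem).** *Let $N\ge2$.*

1. *If $d\ge3$, every system (1.1)–(1.2) is locally well-posed for $u\in H^s$ with*
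$$s>\frac d2+2-\frac1{3N}.$$
*If $d=2$, the same holds for $s>3-\frac1{6N}$.*
2. *Let $2^{d-1}\mid N$ and $l\ge3$. There is a polynomial $W(F)=\frac12|F|^2+O(|F|^l)$ such that (1.3) is ill-posed for $u\in H^s$ whenever*
$$\frac d2+1<s<\frac d2+2-\frac{d-1}{4N}.$$

The systems in part 2 have linear part $\Box$, and their nonlinearity vanishes to any prescribed order. Thus neither a single background speed nor a null condition at the origin gives a gain that is uniform in $N$.

Near a state with several wave speeds, the relevant parameter is the largest multiplicity of a speed. In this setting, ill-posedness close to $7/2$ is also typical.

**Theorem 1.3 (Multiple wave speeds).** *Let $d=3$, and suppose that*
$$\det\big(G^{\alpha\beta}(0)\zeta_\alpha\zeta_\beta\big)=\text{const}\cdot\prod_i(c_i^2|\xi|^2-\tau^2)^{m_i},\qquad\zeta=(\tau,\xi),$$
*with distinct $c_i>0$ and $m:=\max m_i\ge2$.*

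1. *For data with values near $0$, (1.1) is locally well-posed for $s>\frac72-\frac1{3m}$.*
2. *Let $12\mid m$ and $N\ge m(m+3)/2$. Consider (1.3) with $W=W_2+W_3+O(|F|^4)$, where $W_2$ generates the diagonal system with speeds $c_i$ and $W_3$ is a cubic form. For every $W_3$ outside a proper algebraic subset, the system is ill-posed for $\frac52<s<\frac72-\frac3m$.*

The method also applies to first-order symmetric hyperbolic systems
$$A^\alpha(U)\partial_\alpha U=0,\qquad U\in\mathbb R^n,\qquad A^\alpha=(A^\alpha)^T,\quad A^0>0,\tag{1.4}$$
for which Kato's theorem [16] requires $\sigma>\frac d2+1$.

**Theorem 1.4 (A dichotomy for Kato's exponent).** *Fix the linearization $L=A^\alpha(0)\partial_\alpha$.*

1. *If the characteristic variety of $L$ contains no hyperplane, then every system (1.4) with this linearization is locally well-posed, for data with values near $0$, when $\sigma>\frac d2+1-\frac1{3n}$.*
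2. *If it contains a hyperplane, then some system (1.4) with this linearization is ill-posed for all $\frac d2<\sigma<\frac d2+1$.*

**Remark 1.5 (Elastic waves).** In three dimensions, Theorem 1.2 covers every strongly elliptic hyperelastic material, at arbitrary strain, for $s>\frac72-\frac19$. This includes John's harmonic materials [15], for which low-regularity well-posedness is stated as an open problem in [3]. For isotropic materials near the natural state, Theorem 1.3 applies with $m=2$. In Section 7.4, we give an elastic material that is ill-posed for $\frac52<s<\frac{13}4$.

**Remark 1.6.** We determine the optimal exponent of the class (1.1) and the order $1/N$ of the gain. We do not determine $s_N$ exactly for a fixed $N\ge2$. Our results also do not contain the theorem of [3], which reaches $H^{3+}$ for one part of the solution of a special system.

### 1.2. History of Previous Low-Regularity Results

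We state all exponents for $d=3$, with coefficients depending on $\partial u$.

For a single equation, Bahouri–Chemin [4] and Tataru [26] reached $s>13/4$. Tataru [27] improved this to $s>19/6$, and Smith–Tataru [24] showed that the underlying linear estimate is sharp. Klainerman–Rodnianski [18] went further by using the equation satisfied by the metric. Smith–Tataru [25] then proved well-posedness for $s>3$, and Wang [28] gave a geometric proof. This is optimal by Lindblad [21]. Setting $N=1$ in the two bounds of the abstract gives the exponents $3$ and $19/6$ of [21] and [27].

For systems with several characteristic speeds, the published results rely on special structure.

* Disconzi–Luo–Mazzone–Speck [12] and Wang [29] treat the compressible Euler equations with smoother vorticity.
* An–Chen–Yu [3] treat admissible harmonic elastic materials, in which the curl part decouples. They assume $H^{3+}$ for the divergence part and $H^{4+}$ for the curl part. They identify the lack of decoupling as a main obstacle for general wave systems.
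* Schippa–Schnaubelt [22] gain $1/9$ of a derivative for certain anisotropic Maxwell systems.
* Zhang [30] and Giardi [13] go below the classical exponent for incompressible MHD by using a null structure of Alfvén waves.

In the negative direction, An–Chen–Yin [2] proved that the elastic wave system is ill-posed in $H^3$.

### 1.3. Multi-Wave-Speed Properties and Flat Characteristic Cones

It is well known that flat points of a characteristic cone weaken dispersion; see Liess [20] for crystal optics. Suppose that one sheet $\omega(\xi)$ agrees with its tangent plane up to $O(|\xi'|^k)$ at $\xi=(\xi',1)$. A pulse of frequency $\lambda$ and angular width $\lambda^{-1/k}$ then keeps its shape for unit time. For large $k$, such a pulse almost saturates the Sobolev embedding.

The light cone has $k=2$. For a system, however, it is a multiple cone, and an arbitrarily small constant strain splits it. We show that one of the resulting sheets can have $k=2N$. This is the largest order that the degree of the characteristic polynomial allows. The same bound on the degree forces some dispersion in every system.

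### 1.4. Proof Strategy and New Difficulties

**Blueprint for well-posedness.** We use the chain of reductions

> local well-posedness $\Longleftarrow$ frequency-localized Strichartz estimate $\Longleftarrow$ counting of rays $\Longleftarrow$ sublevel estimate for the characteristic polynomial.

**Difficulties from crossing sheets.** The eigenvalues of a general system are only Lipschitz, so there is no smooth diagonalization. Let $g$ be the distance from an eigenvalue to the rest of the spectrum. We follow the corresponding wave only for the time $g\lambda^{-1/3}$. The loss from a small $g$ is recovered, because the characteristic polynomial then has a second small factor.

**Difficulties from rough coefficients.** Our geometric information is algebraic, so it concerns constant coefficients. We show that all rays passing near two given points are governed by one constant state. This state is the average of $U$ on the segment joining the points.

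**Ill-posedness.** We show that a pulse on a flat sheet follows the Burgers equation up to any time before the shock.

**Earlier ideas that we use.** The subdivision of time comes from [4, 26, 27]. Wave packets of width $\lambda^{-2/3}$ for Lipschitz coefficients appear in Koch–Smith–Tataru [19], and this scale goes back to Smith–Sogge [23]. Estimating $L^2L^\infty$ norms by counting packets through two points is an idea of [25]. The Burgers limit uses uniform estimates of Klainerman–Majda type [17] and the infrared cutoff of Alterman–Rauch [1].

### 1.5. Paper Outline

* Section 2 gives a common Hermitian formulation of (1.1) and (1.4).
* Section 3 proves the sublevel estimates.
* Section 4 reduces part 1 of each theorem to a Strichartz estimate, which is proved in Section 5.
* Section 6 proves an ill-posedness criterion.
* Section 7 applies the criterion to obtain part 2 of each theorem.

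### 1.6. Notations

We write $\xi=(\xi',\xi_d)$, $\hat\xi=\xi/|\xi|$, $D=-i\nabla$, and $\|\cdot\|_p$ for the norm of $L^p(\mathbb R^d)$. The $P_\lambda$ are Littlewood–Paley projections, and $\tilde P_\lambda$ is a fattened projection with $\tilde P_\lambda P_\lambda=P_\lambda$. We set
$$\beta(t):=\|\partial U(t)\|_\infty.$$

The operator $a(U,D)$ is the left quantization of $a(U(t,x),\xi)$. If $a$ is smooth and homogeneous in $\xi$, then expansion in spherical harmonics writes it as a rapidly convergent sum of products $a_l(U)Y_l(\xi)$. We call this *separation of variables*.

## 2. A Hermitian Formulation of the Systems

The hyperbolicity conditions are convex in the coefficients. In Sections 2–5, we may therefore modify the coefficients away from $K$. We assume that they are hyperbolic for all $U$ and constant for large $U$.

Both (1.1) and (1.4) take the form
$$\partial_tU+\mathcal A^j(U)\partial_jU=0,\qquad\mathcal A(U,\xi):=\mathcal A^j(U)\xi_j.\tag{2.1}$$
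For (1.1), write $U=(p,F)$, $\Lambda=(-G^{00})^{1/2}$ and $B^j=-2G^{0j}$. Then (2.1) is
$$\Lambda^2\partial_tp+B^j\partial_jp-G^{jk}\partial_jF_k=0,\qquad\partial_tF_j-\partial_jp=0.$$
We call $(p,F)$ *admissible* if $\operatorname{curl}F=0$. This means that its Fourier transform lies in $\mathcal V(\xi)=\{(p,q\otimes\hat\xi)\}$. For (1.4), every function is admissible, and $\mathcal V(\xi)=\mathbb C^n$.

The characteristic polynomial $\mathcal P(U;\zeta)$ is $\det(G^{\alpha\beta}\zeta_\alpha\zeta_\beta)$ or $\det(A^\alpha\zeta_\alpha)$, respectively.

**Lemma 2.1 (Symmetrization).** *There are smooth symbols $S,S'$ of degree $0$ and a smooth Hermitian symbol $H$ of degree $1$ such that*
$$S\mathcal A=HS,\qquad S'S=I\qquad\text{on }\mathcal V(\xi).\tag{2.2}$$
*Moreover, $\det(H(U,\xi)-\tau)$ equals $\mathcal P(U;-\tau,\xi)$ up to a nonvanishing factor that depends only on $U$.*

*Proof of Lemma 2.1.* For (1.4), take $S=(A^0)^{1/2}$, $S'=S^{-1}$ and $H=S^{-1}A^j\xi_jS^{-1}$. For (1.1), take
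$$S(p,F)=\big(\Lambda p,\,A(\hat\xi)^{1/2}F\hat\xi\big),\qquad S'(a,b)=\big(\Lambda^{-1}a,\,A(\hat\xi)^{-1/2}b\otimes\hat\xi\big),$$
$$H=\begin{pmatrix}\Lambda^{-1}B^j\xi_j\Lambda^{-1}&-\Lambda^{-1}A(\xi)^{1/2}\\-A(\xi)^{1/2}\Lambda^{-1}&0\end{pmatrix}.$$
The identities follow by substitution. ∎

## 3. Control of the Characteristic Variety

In this section, we measure how closely a hyperplane can follow the characteristic variety. Let $v_0:=1+\sup|\nabla_\xi H|$.

**Definition 3.1.** A compact set $K'$ of states has *exponent $\kappa$* if
$$\big|\{\xi\in\mathbb S^{d-1}:|\mathcal P(U;-v\cdot\xi,\xi)|\le\delta\}\big|\lesssim\delta^\kappa\qquad(U\in K',\ |v|\le v_0,\ \delta>0).\tag{3.1}$$
It then also has every smaller positive exponent.

**Proposition 3.2 (Sublevel estimates).**

1. *For (1.1), every compact set has exponent $1/N$ if $d\ge3$, and $1/(2N)$ if $d=2$.*
2. *In the setting of Theorem 1.3, a neighborhood of $0$ has exponent $1/m$.*
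3. *In the setting of Theorem 1.4(1), a neighborhood of $0$ has exponent $1/n$.*

The main step is a fact of plane geometry.

**Lemma 3.3.** *Let $P$ be a real polynomial on $\mathbb R^2$ of degree at most $k$. Suppose that $\Omega=\{|P|<\delta\}$ is bounded and contains no segment of length $\ell$. Then $|\Omega|\le C_k\ell^2$.*

*Proof of Lemma 3.3.* By monotone convergence, we may assume that $\pm\delta$ are regular values of $P$. Then $\partial\Omega$ consists of smooth closed curves.

For almost every direction $e$, the solutions of $P=\pm\delta$, $\partial_eP=0$ are nondegenerate. By Bézout's theorem, there are at most $2k^2$ of them. Hence the total absolute curvature of $\partial\Omega$ is at most $2\pi k^2$. In particular, $\Omega$ has at most $k^2$ components.

Parametrize $\partial\Omega$ by arclength as $\gamma(s)$, and let $\Omega_1$ be the set of points $\gamma(s)+t\gamma'(s)$ with $|t|\le\ell$. The Jacobian of this map is $|t||\gamma''(s)|$. Thus $|\Omega_1|\le2\pi k^2\ell^2$.

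Let $z\in\Omega\setminus\Omega_1$. Each half-line from $z$ first meets $\partial\Omega$ within distance $\ell$, and it does so transversally. The exit distance is therefore continuous in the direction. It follows that the component of $z$ is star-shaped about $z$ and has area at most $\pi\ell^2$. Summing over components gives the lemma. ∎

*Proof of Proposition 3.2.* For parts 1 and 2, choose a unit vector $e$ with $v\in\mathbb Re$. On $e^\perp$, the polynomial in (3.1) equals $\det A(U,\xi)\gtrsim|\xi|^{2N}$. For small $\delta$, the set in (3.1) thus stays away from $e^\perp$, and we may use the chart $\xi=e+\eta$, $\eta\in e^\perp$. We obtain a polynomial $P(\eta)$ of degree $2N$ with positive definite leading part. The set $\{|P|\le1\}$ lies in a fixed ball.

On this ball, the derivatives along any line satisfy
$$\sum_{j\le k}|\partial_t^jP|\gtrsim1\tag{3.2}$$
with $k=2N$.

In part 2, we can take $k=2m$. Indeed, at $U=0$ the polynomial $P$ is a product of powers of $c_i^2|\xi|^2-(v\cdot\xi)^2$. No two of these factors vanish together, and each has degree exactly two on every line of the chart. So $P$ vanishes to order at most $2m$ on lines. Compactness then gives (3.2) for $U$ near $0$.

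By (3.2) and Markov's inequality, a segment on which $|P|<\delta$ has length $O(\delta^{1/k})$. If $d=2$, the sublevel set is a union of boundedly many such segments. If $d\ge3$, Lemma 3.3 on two-dimensional slices bounds its measure by $C\delta^{2/k}$.

In part 3, the form $\mathcal P(0;-v\cdot\xi,\xi)$ of degree $n$ is nonzero for every $v$. By compactness, its norm is bounded below for $|v|\le v_0$, and this persists for $U$ near $0$. The Remez inequality [8] states that, for a polynomial $P$ of degree at most $n$ on the unit ball,
$$|\{|P|\le\delta\}|\le C(\delta/\sup|P|)^{1/n}.$$
By homogeneity, this gives (3.1). ∎

## 4. Energy Estimates and Reduction to a Strichartz Estimate

In this section, we derive the well-posedness statements from the following linear estimate.

**Theorem 4.1 (Frequency-localized Strichartz estimate).** *Let $K\subset\operatorname{int}K'$ be compact, where $K'$ has exponent $\kappa\in(0,\frac12)$. Let $U:[0,T_*]\times\mathbb R^d\to K$ be smooth, with $T_*\le1$ and $\int_0^{T_*}\beta\,dt\le1$. If $V$ has spatial spectrum in $|\xi|\approx\lambda\ge2$ and*
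$$(\partial_t+iH(U,D))V=f,$$
*then*
$$\|V\|_{L^2L^\infty}\lesssim\lambda^{\frac d2-\frac\kappa3}\log\lambda\,\big(\|V\|_{L^\infty L^2}+\|f\|_{L^1L^2}\big).\tag{4.1}$$

We fix
$$\sigma>\frac d2+1-\frac\kappa3.\tag{4.2}$$
In particular, $H^\sigma\subset C^{1/2}$.

### 4.1. Energy Estimates

**Lemma 4.2.** *Suppose that $\|U\|_{L^\infty H^\sigma}\le M$. Let $Z$ be admissible with spectrum in $|\xi|\approx\lambda\ge\lambda_0(M)$, and set $V=\tilde P_\lambda S(U,D)Z$. Then, with constants independent of $M$, we have $\|V\|_p\approx\|Z\|_p$ for $p=2,\infty$, and*
$$\|(\partial_t+iH(U,D))V\|_2+\Big|\frac d{dt}\|V\|_2\Big|\lesssim\beta\|Z\|_2+\|(\partial_t+\mathcal A^j(U)\partial_j)Z\|_2.$$

*Proof of Lemma 4.2.* Consider the commutator of a function $a(U)$ with a smooth multiplier of size one at frequency $\lambda$. By its kernel, it has norm $O(\min(\beta\lambda^{-1},M\lambda^{-1/2}))$ on every $L^p$. By separation of variables, products and adjoints of our operators are thus computed on the symbols, up to relative errors of this size. Also, $\partial_t$ falling on $S$ costs $O(\beta)$. The lemma now follows from (2.2) and $H=H^*$. ∎

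We use the standard commutator estimate [5, Chapter 2], [9]: for $\nu\ge1$,
$$\Big(\sum_\lambda\lambda^{2\nu}\|[P_\lambda,a]\nabla Z\|_2^2\Big)^{1/2}\lesssim\|\nabla a\|_\infty\|Z\|_{H^\nu}+\|\nabla a\|_{H^{\nu-1}}\|\nabla Z\|_\infty.\tag{4.3}$$
For $\nu=0$, it holds without the last term.

Let $U$ be a smooth solution with $\|U\|_{L^\infty H^\sigma}\le M$. Let $V_\lambda$ be associated with $P_\lambda U$ by Lemma 4.2. The quantity
$$\|P_{<\lambda_0}U\|_{H^\nu}^2+\sum_{\lambda\ge\lambda_0}\lambda^{2\nu}\|V_\lambda\|_2^2$$
is comparable to $\|U\|_{H^\nu}^2$, with constants independent of $M$. We differentiate the first term using (2.1), and the second using Lemma 4.2, (4.3) and Moser's estimate. For $\nu\ge\sigma$, this gives
$$\|U(t)\|_{H^\nu}\le C_\nu\|U(0)\|_{H^\nu}\exp\Big(C_{\nu,M}\int_0^t(1+\beta)\Big).\tag{4.4}$$

Next, let $U,U'\in L^\infty H^\sigma$ be solutions with $\beta,\beta'\in L^1$. Their difference $Z$ is admissible and satisfies $|(\partial_t+\mathcal A^j(U)\partial_j)Z|\lesssim\beta'|Z|$. The same argument with $\nu=0$ gives
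$$\|U-U'\|_{L^\infty L^2}\le C\|U(0)-U'(0)\|_2,\tag{4.5}$$
where $C$ depends on the norms just listed.

### 4.2. Theorem 4.1 Implies Part 1 of Theorems 1.2–1.4

By Proposition 3.2, it suffices to prove well-posedness under (4.2), for data with values in a compact set $K\subset\operatorname{int}K'$.

**Smooth data.** Classical theory [14, 16] provides a smooth local solution. We make the bootstrap assumptions
$$\|U\|_{L^\infty H^\sigma}\le M:=4C_\sigma D,\qquad\int_0^{T_*}\beta\,dt\le\eta.\tag{4.6}$$
Here, $\eta\le1$ is small enough that $U$ stays in a fixed compact subset of $\operatorname{int}K'$.

By Lemma 4.2, (4.3) and Theorem 4.1,
$$\|P_\lambda U\|_{L^2L^\infty}\le C_M\lambda^{\frac d2-\frac\kappa3-\sigma}\log\lambda\qquad(\lambda\ge\lambda_0).$$
The low frequencies are bounded by Bernstein's inequality, and $|\partial_tU|\lesssim|\nabla U|$. Summing with (4.2), we find $\|\beta\|_{L^2}\le C_M$. Hence $\int\beta\le C_MT_*^{1/2}$.

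Together with (4.4), this improves (4.6) when $T_*=T_*(K,D)$ is small. By (4.4), all higher norms remain bounded. So the smooth solution exists on $[0,T_*]$.

**Rough data.** We follow Bona–Smith [6]. Let $U^\mu$ be the solution with data $P_{\le\mu}U_0$, for large dyadic $\mu$. The sequence
$$c_\mu=\sum_\lambda\min(\lambda/\mu,\mu/\lambda)\,\lambda^\sigma\|P_\lambda U_0\|_2$$
is square summable. By (4.4) and (4.5),
$$\|U^\mu\|_{L^\infty H^{\sigma+1}}\lesssim\mu c_\mu,\qquad\|U^{2\mu}-U^\mu\|_{L^\infty L^2}\lesssim\mu^{-\sigma}c_\mu.$$
Therefore $U^\mu$ converges in $C([0,T_*];H^\sigma)$ to a solution $U$, and
$$\|U-U^\mu\|_{L^\infty H^\sigma}^2\lesssim\sum_{\lambda\ge\mu}c_\lambda^2.$$
This convergence is uniform on compact sets of data. Each $U^\mu$ depends continuously on the data, by (4.4), (4.5) and interpolation, and hence so does $U$. The bound on $\|\beta\|_{L^2}$ passes to the limit, and (4.5) gives uniqueness. ∎

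## 5. Proof of the Strichartz Estimate

In this section, we prove Theorem 4.1. We may assume that $\lambda$ is large and that $\|V\|_{L^\infty L^2}+\|f\|_{L^1L^2}=1$. We set
$$h:=\lambda^{-1/3}.$$

### 5.1. Angular Decomposition

Let $\theta$ range over a maximal $h$-separated subset of $\mathbb S^{d-1}$. Let $\Gamma_\theta(\xi)$ be a smooth partition of unity on the spectrum of $V$, adapted to the sectors $|\xi|\approx\lambda$, $|\hat\xi-\theta|\le2h$. Let $\tilde\Gamma_\theta$ be fattened cutoffs supported in $|\hat\xi-\theta|\le3h$. Define
$$\|z\|_\theta=\frac{|\theta\cdot z|}{h^3}+\frac{|z|}{h^2},\qquad\rho_\theta(z)=\lambda^dh^{d-1}(1+\|z\|_\theta)^{-d-2}.$$
Then $\|\rho_\theta\|_1\lesssim1$ and $\rho_\theta*\rho_\theta\lesssim\rho_\theta$.

Suppose that $a(\xi)$ is homogeneous of degree $0$, with $|\partial^\alpha a|\lesssim h^{-|\alpha|}$ on the unit vectors of the sector. Integration by parts shows that the kernel $\mathcal K$ of $a\tilde\Gamma_\theta$ satisfies
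$$(1+h^{-2}|z|)\,|\mathcal K(z)|\lesssim\rho_\theta(z).\tag{5.1}$$

Set $V_\theta=\Gamma_\theta(D)V$ and $f_\theta=(\partial_t+iH(U,D))V_\theta$. We claim that
$$\Big(\sum_\theta\|f_\theta(t)\|_2^2\Big)^{1/2}\lesssim\|f(t)\|_2+h^{-1}\beta(t).\tag{5.2}$$
Since $\lambda h^2=h^{-1}$, separation of variables reduces this to
$$\sum_\theta\|[a,\Gamma_\theta(D)]Z\|_2^2\lesssim h^4\|\nabla a\|_\infty^2\|Z\|_2^2.$$
Split $a$ at the frequency $ch^{-2}$, with $c$ small. The high part is $O(h^2\|\nabla a\|_\infty)$ in $L^\infty$. For the low part, we can replace $Z$ by $\tilde\Gamma_\theta(D)Z$ and use (5.1). In both cases, the bounded overlap of the sectors gives the claim.

### 5.2. Clusters of Eigenvalues

Let $\omega_1\le\omega_2\le\cdots$ be the eigenvalues of $H(U,\xi)$. For a set $J$ of consecutive indices, let $\omega_J$ be the mean of the $\omega_j$ with $j\in J$. These functions are Lipschitz in $U$ for $|\xi|=1$. They are Lipschitz in $\xi$ with constant $v_0-1$.

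Fix a large constant $C_0$. At a point $(U_0,\theta)$, we divide the spectrum into *clusters* by cutting wherever two consecutive eigenvalues differ by at least $C_0h$. To each cluster $J$ we attach a number $g\in[C_0h,1]$:

* If $|J|\ge2$, then $g=C_0h$.
* If $|J|=1$, then $g$ is the largest number $2^lC_0h\le1$ that does not exceed the distance to the other eigenvalues.

There are $O(\log\lambda)$ possible pairs $(J,g)$.

**Lemma 5.1.** *Suppose that $(U_0,\theta)$ has the cluster $(J,g)$. There is $c>0$, independent of $C_0$, such that the following hold on $|U-U_0|+|\xi-\theta|\le cg$.*

1. *The spectral projection $\pi_J$ is smooth. We have $|\partial^\alpha\pi_J|\lesssim g^{-|\alpha|}$ and, for $|\alpha|\ge1$, $|\partial^\alpha\omega_J|\lesssim g^{1-|\alpha|}$.*
2. *The eigenvalues in $J$ lie within $O(h^2/g)$ of $\omega_J$. At least two eigenvalues lie within $O(g)$ of $\omega_J$.*
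3. *Let $b(U)=\nabla_\xi\omega_J(U,\theta)$. For $|\xi-\theta|\le3h$,*
$$\big|\partial_\xi^\alpha\big[(H-b(U)\cdot\xi)\pi_J\big]\big|\lesssim g^{-1}h^{2-|\alpha|}.$$

*Proof of Lemma 5.1.* The cluster has diameter $O(g)$ and lies at distance at least $g/2$ from the other eigenvalues. The Riesz formula, on a contour of length $O(g)$, gives the bounds for $\pi_J$. The bounds for $\omega_J$ follow from $\partial\omega_J=|J|^{-1}\operatorname{tr}(\pi_J\partial H)$. Part 2 follows from the definition of $g$.

For part 3, note that $(H-\omega_J)\pi_J=0$ if $|J|=1$. If $|J|\ge2$, then $g\approx h$, and the Riesz formula bounds the derivatives of this matrix by $h^{1-|\alpha|}$. Finally, $\omega_J-b\cdot\xi$ vanishes to second order at $\theta$, by Euler's identity. So part 1 bounds it as required. ∎

We choose $C_0\ge10/c$. Let $\Omega_\theta^{J,g}$ be the set of $(t,x)$ at which $(U(t,x),\theta)$ has the cluster $(J,g)$. At each point,
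$$V=\sum_{J,g}\sum_\theta\mathbf 1_{\Omega_\theta^{J,g}}\,\pi_J(U,D)V_\theta.$$

From now on we fix $(J,g)$, and we write $\Omega_\theta=\Omega_\theta^{J,g}$ and $v_\theta=\pi_J(U,D)V_\theta$. Set
$$T:=gh.$$
We partition $[0,T_*]$ into $O(1/T)$ intervals $I$ with
$$\int_I(1+\beta)\,dt\le T.\tag{5.3}$$
Theorem 4.1 follows once we show, for each $I$, that
$$\Big\|\sum_\theta\mathbf 1_{\Omega_\theta}|v_\theta|\Big\|_{L^2(I;L^\infty)}^2\lesssim\lambda^dh^{2\kappa}T.\tag{5.4}$$

### 5.3. Transport Along Rays

For $(t,x)\in\Omega_\theta$ with $t\in I$, let $X(s)=X_\theta(s;t,x)$ solve
$$\dot X=b(U(s,X)),\qquad X(t)=x.$$
By (5.3), $U$ varies by $O(T)\ll g$ along this *ray*. So the ray exists on all of $I$, and Lemma 5.1 applies along it.

**Lemma 5.2 (Transport estimate).** *There are functions $E_\theta\ge0$ with $\int_I(\sum_\theta\|E_\theta\|_2^2)^{1/2}dt\lesssim1$ such that, along every ray,*
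$$\Big|\frac d{ds}v_\theta(s,X(s))\Big|\lesssim(\rho_\theta*E_\theta(s))(X(s)).$$

*Proof of Lemma 5.2.* Put
$$V_\theta^*=|V_\theta|+\lambda^{-1}\sup_{U'}|\partial_UH(U',D)V_\theta|.$$
By separation of variables, $\|V_\theta^*\|_2\lesssim\|V_\theta\|_2$.

Freeze $U_*=U(s,X(s))$ and $b=b(U_*)$. The derivative in question is the value at $X(s)$ of
$$\begin{aligned}&\partial_U\pi_J(U_*,D)[\dot U_*]\,V_\theta+\pi_J(U_*,D)\tilde\Gamma_\theta f_\theta-i\big[(H-b\cdot\xi)\pi_J\big](U_*,D)V_\theta\\&\qquad-i\,\pi_J(U_*,D)\tilde\Gamma_\theta\big(H(U,D)-H(U_*,D)\big)V_\theta.\end{aligned}$$
We apply Lemma 5.1 and (5.1). In the last term, we also use $|U(s,y)-U_*|\le\beta|y-X(s)|$. The four terms are then bounded by the convolution of $\rho_\theta$ with
$$g^{-1}\beta V_\theta^*,\qquad|f_\theta|,\qquad\lambda h^2g^{-1}V_\theta^*,\qquad\lambda h^2\beta V_\theta^*,$$
respectively. We may therefore take $E_\theta=|f_\theta|+T^{-1}(1+\beta)V_\theta^*$. The bound on $E_\theta$ follows from (5.2) and (5.3). ∎

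The flow also preserves $\|\cdot\|_\theta$ up to constants. Indeed, two rays $X,X'$ with the same $\theta$ satisfy
$$|\dot X-\dot X'|\lesssim g^{-1}\beta|X-X'|,\qquad|\theta\cdot(\dot X-\dot X')|\lesssim\beta|X-X'|.$$
The first bound follows from Lemma 5.1 if the two states are within $cg/2$ of each other, and from $|b|\lesssim1$ otherwise. The second holds because $\theta\cdot b(U)=\omega_J(U,\theta)$ is Lipschitz. Hence $\|X-X'\|_\theta$ changes at a relative rate $O(\beta/h)$. Since $\int_I\beta/h\le1$, we obtain
$$\|X(s)-X'(s)\|_\theta\approx\|X(s')-X'(s')\|_\theta\qquad(s,s'\in I).\tag{5.5}$$

### 5.4. Counting the Rays Through Two Points

**Lemma 5.3.** *Let $t,t'\in I$ with $\Delta=|t'-t|>0$. Let $x,x'\in\mathbb R^d$ and $R\ge1$. Let $\Theta$ be the set of $\theta$ with $(t,x)\in\Omega_\theta$ and $\|X_\theta(t';t,x)-x'\|_\theta\le R$. Then*
$$h^{d-1}\#\Theta\lesssim(RhT/\Delta)^{2\kappa}.$$

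*Proof of Lemma 5.3.* We may assume that $RhT/\Delta$ is small. Set
$$\delta=\frac{Rh^3}\Delta,\qquad v=\frac{x'-x}{t'-t}.$$
Since $\Delta\le T=gh$ and $g\ge h$, we have
$$h^2/g\le\delta\le RhT/\Delta,\qquad\delta(\delta+g)\lesssim(RhT/\Delta)^2.\tag{5.6}$$

Let $\bar U$ be the average of $U$ on the straight segment from $(t,x)$ to $(t',x')$. It does not depend on $\theta$. For $\theta\in\Theta$, let $\bar U_\theta$ be the average of $U$ on the ray between the times $t$ and $t'$.

On the ray, $|U-\bar U_\theta|\lesssim T$, and so $|\dot X-b(\bar U_\theta)|\lesssim T/g=h$. Hence the ray stays within $O(Rh^2)$ of the segment. It follows that
$$|v-b(\bar U_\theta)|\lesssim h+\frac{Rh^2}\Delta\lesssim\frac\delta h,\qquad|\bar U-\bar U_\theta|\lesssim\frac{Rh^2}\Delta\int_I\beta\le\delta.\tag{5.7}$$

Next, we average the identity $\theta\cdot\dot X=\omega_J(U,\theta)$ along the ray and expand about $\bar U_\theta$. The linear term has average zero. The quadratic term is $O(T^2/g)=O(\delta)$. Thus
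$$v\cdot\theta=\omega_J(\bar U_\theta,\theta)+O(\delta).$$
Expanding in $\xi$ and using (5.6)–(5.7), we get
$$|\omega_J(\bar U_\theta,\xi)-v\cdot\xi|+|\omega_J(\bar U,\xi)-v\cdot\xi|\lesssim\delta\qquad\text{for }|\xi-\theta|\le h.\tag{5.8}$$
The union of these caps over $\theta\in\Theta$ has measure $\gtrsim h^{d-1}\#\Theta$.

Suppose first that $|v|>v_0$. Then the homogeneous function $v\cdot\xi-\omega_J(\bar U,\xi)$ increases at rate at least $1$ in the direction of $v$. The union of the caps therefore has measure $O(\delta)$, which suffices because $2\kappa<1$.

Suppose now that $|v|\le v_0$. By (5.7), (5.8) and Lemma 5.1(2), the matrix $H(\bar U,\xi)-v\cdot\xi$ has one eigenvalue of size $O(\delta)$ and another of size $O(\delta+g)$. Its remaining eigenvalues are bounded. By Lemma 2.1, on all the caps,
$$|\mathcal P(\bar U;-v\cdot\xi,\xi)|\lesssim\delta(\delta+g).$$
The state $\bar U$ is within $O(\delta+T)$ of $K$, so it lies in $K'$. The lemma follows from (3.1) and (5.6). ∎

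### 5.5. Proof of (5.4)

Fix $s\in I$ and a measurable function $x(t)$. Define $\mathcal T_s:\ell^2_\theta L^2_x\to L^2(I)$ by
$$\mathcal T_sE(t)=\sum_\theta\mathbf 1_{\Omega_\theta}(t,x(t))\,(\rho_\theta*E_\theta)\big(X_\theta(s;t,x(t))\big).$$
By $\rho_\theta*\rho_\theta\lesssim\rho_\theta$ and (5.5), the kernel of $\mathcal T_s\mathcal T_s^*$ is at most
$$C\sum_\theta\mathbf 1_{\Omega_\theta}(t,x(t))\,\rho_\theta\big(X_\theta(t';t,x(t))-x(t')\big).$$
By Lemma 5.3, summed over dyadic $R$, this is $O\big(\lambda^d(hT/|t-t'|)^{2\kappa}\big)$. Since $2\kappa<1$ and $|I|\le T$, Schur's test gives
$$\|\mathcal T_s\|^2\lesssim\lambda^dh^{2\kappa}T.$$

Let $t_0$ be the left endpoint of $I$. By Lemma 5.2,
$$\sum_\theta(\mathbf 1_{\Omega_\theta}|v_\theta|)(t,x(t))\lesssim\mathcal T_{t_0}\big(|V_\theta(t_0)|\big)(t)+\int_I\mathcal T_s\big(E_\theta(s)\big)(t)\,ds.$$
We take the $L^2(I)$ norm and apply Minkowski's inequality. Since $x(t)$ is arbitrary, (5.4) follows. This proves Theorem 4.1. ∎

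## 6. Ill-Posedness Driven by a Flat Sheet

In this section, (2.1) is a system of conservation laws with a uniformly convex entropy near a state $\bar U$. In particular, it has a smooth positive definite symmetrizer $A^0(U)$.

The main case is (1.3) with $W''>0$ near $\bar F$, written as
$$\partial_tp=\operatorname{div}W'(F),\qquad\partial_tF=\nabla p,\qquad\bar U=(0,\bar F).\tag{6.1}$$

**Definition 6.1.** Let $k\ge2$. The state $\bar U$ is *$k$-flat* if the following hold.

1. Near $\xi=e_d$, the matrix $\mathcal A(\bar U,\xi)$ has an eigenvalue of constant multiplicity of the form $\omega(\xi)=v\cdot\xi+O(|\xi'|^k)$. Let $\pi(\xi)$ be its spectral projection.
2. There is $r\ne0$ in the range of $\pi(e_d)$ such that $q:=d\mathcal A^d(\bar U)[r]\,r$ satisfies $\pi(e_d)q=\gamma r$ with $\gamma\ne0$.

For (6.1), these conditions hold if $A(\bar F,(\xi',1))$ has a simple eigenvalue $\omega^2$ with
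$$\omega^2=\omega_0^2+O(|\xi'|^k),\qquad W'''(\bar F)(e\otimes e_d)^3\ne0.\tag{6.2}$$
Here, $\omega_0>0$, and $e$ is the unit eigenvector at $\xi'=0$. Indeed, we take $v=\omega_0e_d$ and $r=(-\omega_0e,e\otimes e_d)$. Then $\gamma$ is the derivative of the eigenvalue along $r$, which is $W'''(\bar F)(e\otimes e_d)^3/(2\omega_0)$. For (6.1), "$k$-flat" will always mean (6.2).

**Proposition 6.2 (Norm inflation near a flat state).** *Let $\bar U$ be $k$-flat, and let*
$$\frac d2<\sigma<\frac d2+1-\frac{d-1}{2k}.\tag{6.3}$$
*For every $\varepsilon>0$, there is a smooth admissible solution $U^\varepsilon$ on $[0,t_\varepsilon]$, $t_\varepsilon<\varepsilon$, such that $U^\varepsilon-\bar U$ is supported in $|x|<\varepsilon$ and*
$$|U^\varepsilon-\bar U|<\varepsilon,\qquad\|U^\varepsilon(0)-\bar U\|_{H^\sigma}<\varepsilon,\qquad\|U^\varepsilon(t_\varepsilon)-\bar U\|_{H^\sigma}>\varepsilon^{-1}.$$

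*Proof of Proposition 6.2.* **Step 1: The profile.** Choose $\Phi\in C_c^\infty(\mathbb R^d)$ such that $\phi_0=\partial_d\Phi$ satisfies $\gamma\partial_d\phi_0\ge-1$, with equality on an open set. The solution of
$$\partial_\tau\phi+\gamma\phi\,\partial_d\phi=0,\qquad\phi(0)=\phi_0,$$
is smooth and compactly supported for $\tau<1$. Its $L^2$ norm is constant, while
$$\|\partial_d\phi(\tau)\|_2^2=\int\frac{(\partial_d\phi_0)^2}{1+\gamma\tau\,\partial_d\phi_0}\,dX\longrightarrow\infty\qquad(\tau\to1).$$
Since $\sigma>1$, interpolation gives
$$\big\||D_d|^\sigma\phi(\tau)\big\|_2\to\infty\qquad(\tau\to1).\tag{6.4}$$

**Step 2: Rescaling.** Choose $k'\in(1,k)$ such that (6.3) still holds with $k'$ in place of $k$. Let $a\to0$, set $\vartheta=a^{1/k'}$, and write
$$U=\bar U+aY(\tau,X),\qquad\tau=\lambda at,\qquad X=\big(\lambda\vartheta(x'-v't),\ \lambda(x_d-v_dt)\big).$$
Put $\vartheta_j=\vartheta$ for $j<d$ and $\vartheta_d=1$. The system becomes
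$$\partial_\tau Y+\sum_j\mathcal B^j(Y)\partial_jY=0,\qquad\mathcal B^j(Y)=a^{-1}\vartheta_j\big(\mathcal A^j(\bar U+aY)-v_j\big).\tag{6.5}$$
It does not involve $\lambda$.

We take $Y(0)=r\phi_0$. For (6.1), we take instead
$$Y(0)=\big(-\omega_0e\,\phi_0,\ e\otimes(\vartheta\nabla'\Phi,\partial_d\Phi)\big).$$
This makes $U(0)$ admissible, and it converges to $r\phi_0$.

**Step 3: The Burgers limit.** Fix $\tau_1<1$ and an integer $L>\frac d2+1$. We claim that, for small $a$, the solution $Y$ exists on $[0,\tau_1]$, and that
$$Y\to r\phi\quad\text{in }C([0,\tau_1];H^L)\qquad(a\to0).\tag{6.6}$$

Let $0\le\chi\le1$ be an even smooth cutoff with compact support in $\{\xi_d\ne0\}$, and write $\chi$ also for $\chi(D)$. We have $\pi(e_d)(\gamma r-q)=0$, and $\mathcal A^d(\bar U)$ is diagonalizable. So there is $q_1$ with
$$(\mathcal A^d(\bar U)-v_d)q_1=\gamma r-q.$$
Extend $\pi$ as an even homogeneous function, and set
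$$Y_{\rm app}=\pi(\vartheta D',D_d)\,r\,\chi\phi+\tfrac a2\,q_1\,\chi(\phi^2).$$

The constant-coefficient spatial part of (6.5), applied to the first term, is $O(\vartheta^k/a)=o(1)$. Hence, as $a\to0$, the residual of $Y_{\rm app}$ converges in $C([0,\tau_1];H^L)$ to
$$r\,\chi\partial_\tau\phi+(\gamma r-q)\,\chi(\phi\,\partial_d\phi)+q\,\chi\phi\,\partial_d\chi\phi=q\,\big(\chi\phi\,\partial_d\chi\phi-\chi(\phi\,\partial_d\phi)\big).$$
This tends to zero as $\chi\to1$ almost everywhere. Also, $Y_{\rm app}\to r\chi\phi$, which is bounded in $H^{L+1}$ uniformly in $\chi$.

The difference $Z=Y-Y_{\rm app}$ satisfies
$$\partial_\tau Z+\mathcal B^j(Y)\partial_jZ=-\mathrm{Res}-\big(\mathcal B^j(Y)-\mathcal B^j(Y_{\rm app})\big)\partial_jY_{\rm app}.$$
All derivatives of $\mathcal B^j$ of positive order are bounded uniformly in $a$. While $\|Z\|_{H^L}\le1$, the symmetrizer $A^0(\bar U+aY)$ has a bounded $\tau$-derivative, and $\partial_j(A^0\mathcal B^j)$ is bounded. The usual energy estimate therefore gives
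$$\|Z\|_{L^\infty H^L}\le C\big(\|Z(0)\|_{H^L}+\|\mathrm{Res}\|_{L^1H^L}\big),$$
with $C$ independent of $a$ and $\chi$. We choose $\chi$ close to $1$, and then $a$ small. A continuity argument proves (6.6).

**Step 4: The norms.** Set $\mathcal N=a\lambda^{\sigma-\frac d2}\vartheta^{-\frac{d-1}2}$. For $\lambda\ge1$ and $t_\varepsilon=\tau_1/(\lambda a)$, we have
$$\|U(0)-\bar U\|_{H^\sigma}\le C_\Phi\mathcal N,\qquad\|U(t_\varepsilon)-\bar U\|_{H^\sigma}\ge\mathcal N\big\||D_d|^\sigma Y(\tau_1)\big\|_2.$$
Define $\lambda$ by $\mathcal N=\varepsilon/(2C_\Phi)$, so that
$$\lambda^{\sigma-\frac d2}=\mathcal N\,a^{-1+\frac{d-1}{2k'}}.$$
By the choice of $k'$, we have $\lambda a\to\infty$ as $a\to0$. Thus $t_\varepsilon\to0$. The support also shrinks to a point, by $\lambda\vartheta\ge\lambda a$ and finite speed of propagation. We now choose $\tau_1$ by (6.4), and then $a$ by (6.6). ∎

**Corollary 6.3 (Ill-posedness criterion).** *Suppose that the entropy is uniformly convex near $0$, and that every neighborhood of $0$ contains a $k$-flat state. Then the system is ill-posed in the range (6.3).*

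*Proof of Corollary 6.3.* Take a small $k$-flat state $\bar U$. Choose smooth, admissible, compactly supported data of size $O(|\bar U|)$ that equal $\bar U$ for $|x|\le2$. For a short time, their solution $U^b$ remains of size $O(|\bar U|)$ and equals $\bar U$ for $|x|\le1$. For small $\varepsilon$, the function $U^b+U^\varepsilon-\bar U$ is thus a solution. It exhibits norm inflation.

For non-existence, take disjoint balls $B_j\subset\{|x|<1\}$, and cutoffs $\chi_j\in C_c^\infty(\frac12B_j)$ that equal $1$ near the centers. Let $C_j$ be the norm of multiplication by $\chi_j$ on $H^\sigma$. To $U^b(0)$, add the functions $U^{\varepsilon_j}(0)-\bar U$, translated to these centers. We choose $\varepsilon_j\le(jC_j)^{-1}$ small compared with the region where $\chi_j=1$, and with $\sum\varepsilon_j$ small.

Suppose that these data have a solution $U\in L^\infty([0,T];H^\sigma)$. By the equation, $U$ is continuous in $(t,x)$ and locally $H^1$. It therefore stays near $0$ for a short time and satisfies the entropy identity.

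Weak–strong uniqueness [10, Chapter V], [11] states that a bounded entropy solution coincides with a Lipschitz solution in a cone of fixed slope, provided that their data agree on its base. For large $j$, the solution $U$ thus equals the translate of $U^{\varepsilon_j}$ on $[0,t_{\varepsilon_j}]\times\frac12B_j$. Hence
$$\varepsilon_j^{-1}\le\|\chi_j(U-U^b)(t_{\varepsilon_j})\|_{H^\sigma}\le C_j\|(U-U^b)(t_{\varepsilon_j})\|_{H^\sigma}.$$
The last norm is at least $j$. This is a contradiction, since $U$ is bounded and weakly continuous in $H^\sigma$. ∎

## 7. Construction of Systems with Flat Sheets

In this section, we verify the hypothesis of Corollary 6.3 in each case.

### 7.1. Proof of Theorem 1.2(2)

Let $n=N/2$, and write $u=(y,w)\in\mathbb R^n\times\mathbb R^n$. There is an $n\times n$ matrix $\Sigma(\xi')$, linear in $\xi'\in\mathbb R^{d-1}$, with
$$\Sigma^T\Sigma=\Sigma\Sigma^T=|\xi'|^2I.$$
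To obtain it, start from the $1\times1$ matrix $\xi_1$. For $j=2,\dots,d-1$, replace $\Sigma$ by $\begin{pmatrix}\Sigma&\xi_jI\\-\xi_jI&\Sigma^T\end{pmatrix}$. Then take a direct sum of copies, which is possible because $2^{d-2}\mid n$.

Let $\mathsf Jy=(y_2,\dots,y_n,0)$, and let $\varsigma=\partial_1w_1$. Define
$$\begin{aligned}W={}&\tfrac12|\nabla u|^2+\varsigma^l\,\partial_dw\cdot\Sigma(\nabla')(I-\mathsf J)y\\&+\tfrac12\varsigma^{2l}\big(|\partial_dw|^2+|\mathsf J\partial_dy|^2\big)+\varsigma^l(\partial_dy_1)^3.\end{aligned}\tag{7.1}$$
This polynomial is uniformly convex near $0$.

Let $\bar F$ be the gradient whose only nonzero entry is $\varsigma=\epsilon^{1/l}$, with $\epsilon>0$ small. The factors multiplying the powers of $\varsigma$ in (7.1) are at least quadratic in the other entries, and they do not contain $\varsigma$. Hence the quadratic form of $A(\bar F,\xi)$ is
$$\xi_d^2\big(|y|^2+|w|^2\big)+|\Sigma y+\epsilon\xi_dw|^2+|\Sigma^Tw-\epsilon\xi_d\mathsf Jy|^2.\tag{7.2}$$

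Set $\xi_d=1$. All eigenvalues are at least $1$. At $\xi'=0$, the eigenvalue $1$ is simple, and its eigenvector $e$ is the $y_1$ direction. Now test (7.2) on
$$y=(1,-t,t^2,\dots,(-t)^{n-1}),\qquad w=-\epsilon^{-1}\Sigma y,\qquad t=|\xi'|^2/\epsilon^2.\tag{7.3}$$
The second term of (7.2) vanishes. The third equals $\epsilon^2|(t+\mathsf J)y|^2=\epsilon^2t^{2n}$. The lowest eigenvalue is therefore
$$\omega^2=1+O(|\xi'|^{2N}).$$
Finally, $W'''(\bar F)(e\otimes e_d)^3=6\epsilon\ne0$.

So (6.2) holds with $k=2N$ for every small $\epsilon$. Corollary 6.3, with $s=\sigma+1$, gives the result. ∎

### 7.2. Proof of Theorem 1.3(2)

Let $k=m/3$, so that $4\mid k$. By rescaling time, we may assume that a speed of multiplicity $m$ equals $1$.

**Step 1: A flat sheet that persists under perturbation.** Let $\eta\in\mathbb R^2$, $z=\eta_1+i\eta_2$ and $\Sigma=\Sigma(\eta)$. On $\mathbb R^m=\mathbb R^{k/2}\times\mathbb R^{k/2}\times\mathbb C^k$, consider the quadratic form
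$$|\Sigma y+w|^2+|\Sigma^Tw-\mathsf Jy|^2+|\zeta_0-y_1|^2+\sum_{j=0}^{k-1}|z\zeta_j-\zeta_{j+1}|^2,\qquad\zeta_k:=0.$$
Its matrix is $|\eta|^2I+L_*(\eta)+M_*$, with $L_*$ linear in $\eta$. The kernel of $M_*$ is spanned by one unit vector $e_*$.

Define $E(\eta)\in\mathbb R^m$ by (7.3), with $\epsilon=1$ and $n=k/2$, and by $\zeta_j=z^j$ for $j<k$. On this vector, the form is $O(|\eta|^{2k})$. The form is nonnegative, and its second eigenvalue is bounded below near $\eta=0$. Hence its lowest eigenvalue is $\mu(\eta)=O(|\eta|^{2k})$, with unit eigenvector $E/|E|+O(|\eta|^k)$.

A variation $\dot M$ of $M_*$ thus changes $\mu$ at the rate
$$|E|^{-2}\,E\cdot\dot ME+O(|\eta|^k).$$
The products of components of $E$ span the real and imaginary parts of all $z^i\bar z^j$ with $i,j<k$. Consider the map that sends a symmetric matrix $M$ to the Taylor polynomial, of degree less than $k$, of the lowest eigenvalue of $|\eta|^2I+L_*(\eta)+M$. We have shown that this map vanishes at $M_*$ and is a submersion there.

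**Step 2: Reduction to a block.** For $(F,\xi')$ near $0$, exactly $m$ eigenvalues of $A(F,(\xi',1))$ are close to $1$. We separate them from the others by a smooth orthogonal conjugation that is the identity at $F=0$. The resulting $m\times m$ block is
$$\mathsf A(F,\xi')=(1+|\xi'|^2)I+M[F]+L[F](\xi')+Q[F,F]+O\big((|F|+|\xi'|)^3\big).$$
Here, $Q$ is quadratic. The matrices $M[F]$ and $L[F](\xi')$ correspond to the following forms in $e\in\mathbb R^m$:
$$W'''(0)(F,e\otimes e_3,e\otimes e_3),\qquad2W'''(0)\big(F,e\otimes(\xi',0),e\otimes e_3\big).$$

We impose two conditions on $W_3$:

* The linear map $F\mapsto(M[F],L[F])$ is onto its target, which has dimension $\frac32m(m+1)$.
* $W'''(0)(e_*\otimes e_3)^3\ne0$.

The other $N-m$ rows of $F$ have $3(N-m)\ge\frac32m(m+1)$ entries. Each of these entries can multiply an arbitrary quadratic form in the first $m$ rows. So the first condition holds for some $W_3$. Consequently, both conditions hold outside a proper algebraic subset.

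**Step 3: Choice of the state.** Choose $F_1$ with $M[F_1]=0$ and $L[F_1]=L_*$. For $M$ near $M_*$, choose $F_2$, affine in $M$, with $M[F_2]+Q[F_1,F_1]=M$. The matrix
$$\epsilon^{-2}\big(\mathsf A(\epsilon F_1+\epsilon^2F_2,\ \epsilon\eta)-I\big)$$
extends smoothly to $\epsilon=0$, where it equals $|\eta|^2I+L_*(\eta)+M$.

By Step 1 and the implicit function theorem, there is $M(\epsilon)\to M_*$ for which the lowest eigenvalue of this matrix is simple and $O(|\eta|^k)$. Its eigenvector at $\eta=0$ tends to $e_*$. So (6.2) holds at $\bar F=\epsilon F_1+\epsilon^2F_2$ for all small $\epsilon>0$. Corollary 6.3 gives ill-posedness for $\frac52<s<\frac72-\frac1k$. ∎

### 7.3. Proof of Theorem 1.4(2)

After a linear change of unknowns, we may assume that $A^0(0)=I$. The time direction is noncharacteristic, so the hyperplane has the form $\tau+v\cdot\xi=0$. Thus $v\cdot\xi$ is an eigenvalue of $A^j(0)\xi_j$ for all $\xi$.

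Its multiplicity is constant near a direction where that multiplicity is smallest. We rotate this direction to $e_d$ and let $r$ be a unit eigenvector there. The system
$$LU+\tfrac12\,r\,\partial_d(r\cdot U)^2=0$$
is symmetric and has the entropy $\frac12|U|^2$. For this system, $q=r$, and so the state $0$ is $k$-flat for every $k$. Corollary 6.3 applies. ∎

### 7.4. An Elastic Material

Let $d=N=3$. Consider the Saint Venant–Kirchhoff energy
$$W=\tfrac12E:\mathbb CE,\qquad E=\tfrac12(F+F^T+F^TF).$$
We take $\mathbb C$ transversely isotropic, with Voigt constants
$$c_{11}=8,\quad c_{12}=4,\quad c_{13}=-2,\quad c_{33}=3,\quad c_{44}=4,\quad c_{66}=2.$$
This tensor is positive definite. Adding a small positive multiple of the null Lagrangian $(\operatorname{tr}F)^2-\operatorname{tr}F^2$ makes $W$ uniformly convex near $0$ and does not change (1.3).

At $F=0$ and $\xi=(\xi_1,0,1)$, we have
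$$A-3I=\begin{pmatrix}1+8\xi_1^2&0&2\xi_1\\0&1+2\xi_1^2&0\\2\xi_1&0&4\xi_1^2\end{pmatrix},\qquad\det(A-3I)=32\,\xi_1^4(1+2\xi_1^2).$$
Moreover, $W'''(0)(e_3\otimes e_3)^3=9$. By rotational symmetry about $e_3$, (6.2) holds at $\bar F=0$ with $k=4$. This material is therefore ill-posed for $\frac52<s<\frac{13}4$.
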